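\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\Tp}{\mathrm{Tp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GHilb}{\mathrm{GHilb}}
\newcommand{\Euler}{\mathrm{Euler}}

\title[Equidimensional Thom polynomials and Chern positivity]{Equidimensional Thom polynomials of Morin singularities are not Chern positive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rim\'anyi conjectured that Thom polynomials of Morin singularities have nonnegative coefficients in the Chern monomial basis. We disprove the weakest case of this conjecture, that of maps between manifolds of equal dimension: the Thom polynomial of $A_{131}$ has a negative coefficient. The conjecture therefore fails in every relative dimension. The proof combines an exactly solvable integral on the Hilbert scheme of points of $\CC^3$ with the geometry of a simple elliptic surface singularity.
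\end{abstract}

\maketitle

\section{Introduction}

We compare the equidimensional Thom polynomial of the Morin singularity $A_d$ with a tautological integral on the Hilbert scheme of points, and we evaluate this integral in closed form on a large family of Chern classes. For small $d$ the two agree. For $d=131$ they differ by an explicit term, which is so large that the Thom polynomial must have a negative coefficient.

Let $f:X\to X'$ be a holomorphic map of relative dimension $\ell=\dim X'-\dim X\ge0$. It has a \emph{Morin singularity} $A_d$ at a point if its local algebra there is $\CC[t]/t^{d+1}$. For generic $f$ the class of the closure of the $A_d$ locus is a universal polynomial $\Tp_d^\ell$ in the classes $c_i=c_i(f^*TX'-TX)$, the \emph{Thom polynomial}. We write $\Tp_d=\Tp^0_d$. For example
\begin{align*}
\Tp_3&=c_1^3+3c_1c_2+2c_3,\\
\Tp_5&=c_1^5+10c_1^3c_2+25c_1^2c_3+10c_1c_2^2+38c_1c_4+12c_2c_3+24c_5.
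\end{align*}
Rim\'anyi \cite{R1} computed $\Tp_d$ for $d\le8$ and conjectured that Thom polynomials of Morin singularities have nonnegative coefficients; see also \cite[\S13]{FR}. By the theory of Thom series \cite{BS1,FR},
\begin{equation}\label{shift}
[c_{\lambda_1}\cdots c_{\lambda_d}]\,\Tp_d=[c_{\lambda_1+\ell}\cdots c_{\lambda_d+\ell}]\,\Tp_d^\ell\qquad(\lambda_i\ge0,\ c_0=1),
\end{equation}
where brackets denote coefficients. So the conjecture for any one $\ell$ implies the conjecture for $\ell=0$.

Pragacz and Weber \cite{PW} proved the weaker property of Schur positivity. B\'erczi and Szenes \cite{BS1} found an iterated residue formula for $\Tp^\ell_d$, verified the conjecture for $d\le4$, and proposed a stronger one. B\'erczi used a strengthened form as a hypothesis in an approach to the Green--Griffiths--Lang conjecture \cite{B1}. In \cite{B2}, which is the starting point of this paper, he suggested a toric partial fraction decomposition of the residue formula as a route to a proof. For recent discussions of the conjecture see \cite{R2,BF}.

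The formulas of \cite{BS1,B2} integrate over models of the curvilinear Hilbert scheme, and they have been made explicit only for small $d$. We work instead with the locus of all germs of multiplicity at least $d+1$. This locus carries a natural cycle whose class is much easier to compute. The price is that it has components other than $\overline{A_d}$, because not all complete intersections are limits of curvilinear schemes, a phenomenon that goes back to Granger and Iarrobino \cite{Gr,Ia}. We isolate one such component and compute its multiplicity.

Our cycle is modelled on Kazarian's residual polynomials for multiple points \cite{Kaz}, whose relation to Morin singularities was conjectured by Rim\'anyi \cite{MR} and is the subject of \cite{BS2}. We use no result on multiple points.

\section{The strategy and the result}

For a germ $f:(\CC^n,0)\to(\CC^n,0)$ let $\mu(f)$ be the dimension of its local algebra, and let $W_d$ be the set of jets with $\mu(f)\ge d+1$. The argument has four steps.

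1) The trace on the tautological bundle of the Hilbert scheme defines a cycle class of codimension $d$ supported on $W_d$. It contains $\overline{A_d}$ with multiplicity one. We denote its equivariant class by $M_d$ (\S\ref{sec:trace}).

2) If one weight of the source is zero, then $M_d$ is the logarithm of an integral in one variable fewer. For $n=3$ this is an integral over the smooth Hilbert scheme of the plane. We deduce differential equations for the $M_d$ and bound their coefficients (\S\ref{sec:loc}).

3) We view a germ in three variables as a pair of functions on a surface $S$. If $S$ is smooth or a rational double point, there is no extra component. If $S$ is simple elliptic of degree one and $d=131$, there is exactly one. It consists of pairs vanishing to orders $12$ and $11$, and it has the expected codimension (\S\ref{sec:surf}).

4) The multiplicity of this component is about $2.4\cdot10^{65}$ (\S\ref{sec:mult}). We apply a linear functional which sees no other surface singularities. The extra term exceeds both the bound on $M_{131}$ and the bound that positivity would impose on $\Tp_{131}$ (\S\ref{sec:proof}).

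\begin{maintheorem}
Write $\Tp_{131}=\sum_{\lambda\vdash131}t_\lambda c_\lambda$, and let $p(\lambda)$ be the number of parts of $\lambda$ which are at least $2$. Then
\[
\sum_\lambda\binom{p(\lambda)}{60}t_\lambda<1.3\cdot10^{63}
\qquad\text{and}\qquad
\sum_\lambda\binom{p(\lambda)}{60}|t_\lambda|>4\cdot10^{65}.
\]
In particular $t_\lambda<0$ for some $\lambda$ with $p(\lambda)\ge60$, and $\Tp^\ell_{131}$ has a negative coefficient for every $\ell\ge0$.
\end{maintheorem}

The proof does not single out the negative monomial, and we do not claim that $131$ is the smallest such order.

Steps 1)--3) also give a closed formula for small $d$. For a box $(i,j)$, $i,j\ge0$, of a Young diagram $\pi$ put $w=ia_1+ja_2$. Let $A$ and $L$ be the numbers of boxes beyond it in the $i$ and $j$ directions. Set
\begin{equation}\label{Z2}
\cZ_2=\sum_\pi(-q)^{|\pi|}\prod_{(i,j)\in\pi}\frac{(b_1+w)(b_2+w)(b_3+w)}{(La_2-(A+1)a_1)(Aa_1-(L+1)a_2)}.
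\end{equation}
This is Nekrasov's rank one partition function with three masses \cite{Ne}.

\begin{theorem}\label{thm:formula}
For $d\le21$,
\[
\Tp_d\left(\frac{(1+b_1)(1+b_2)(1+b_3)}{(1-a_1)(1-a_2)}\right)=-\frac{(d+1)a_1a_2}{b_1b_2b_3}\,[q^{d+1}]\log\cZ_2 .
\]
For $d\le11$ this determines $\Tp_d$ completely.
\end{theorem}

The computation of $\Tp_d$ for $d>9$ is listed as open in \cite[\S13]{FR}.

\medskip
\noindent\textbf{Example.} Take $c_1=-2$, $c_2=u$ and $c_i=-u$ for $i\ge3$. The recursion \eqref{system} below, with $a=0$ and $\e=1$, gives $M_3=-8-8u$ and $M_5=-32-128u-32u^2$. These are the values of the polynomials $\Tp_3$ and $\Tp_5$ displayed above.

\section{Hilbert schemes and the trace cycle}\label{sec:trace}

\subsection{Conventions}
Put $D=d+1$ and fix $r\gg D$. Let $P$ be the space of polynomials of degree at most $r$ in $x_1,\dots,x_n$, and let $P_0\subset P$ consist of those vanishing at the origin. Then $J=P_0^n$ is the space of $r$-jets. The contact group acts on $J$ and preserves the closed set $W_d$.

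We use rational Chow groups, equivariant for the diagonal torus of source and target, and we define integrals by localisation \cite{EG}. The function $x_i$ has weight $a_i$, and the $j$th axis of the target has weight $b_j$. Then
\[
[\overline{A_d}\subset J]=\Tp_d(c),\qquad c=\prod_j(1+b_j)\Big/\prod_i(1-a_i).
\]

\subsection{The trace cycle}
Let $\GHilb^D(\CC^n)$ be the closure of the locus of reduced subschemes in the Hilbert scheme of $D$ points. Let $\cE$ be the tautological bundle, with fibre $H^0(\cO_Z)$ at $Z$, and write $\cE(b)$ for its twist by the weight $b$. The pairs $(f,Z)$ with $f\in P^n$ and $f|_Z=0$ form a vector bundle over $\GHilb^D(\CC^n)$. Let $\mathcal X$ be the universal subscheme over this bundle. Its points are triples $(f,Z,p)$ with $p\in Z$, and it has pure dimension $\dim P^n$.

The functional $\phi\mapsto\Tr_{\cO_Z}(\phi)-D\phi(p)$ is an invariant section $\tau$ of $(\cE/\cO)^*$ on $\mathcal X$. It vanishes exactly when $Z$ is supported at $p$. Hence the zero set of the section $(p,\tau)$ of $\CC^n\oplus(\cE/\cO)^*$ is proper over $J$ and maps into $W_d$. The \emph{trace cycle}
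\[
\mathsf M_d\in A_{\dim J-d}(W_d)
\]
is the push-forward of the localised Euler class of this section. Let $M_d\in\QQ[a_i,b_j]$ be its class in $J$. It is symmetric in the $a_i$ and in the $b_j$. By construction,
\begin{equation}\label{Mint}
\frac{b_1\cdots b_n}{\prod_i(-a_i)}\,M_d=(-1)^dD\int_{\GHilb^D(\CC^n)}c_d(\cE)\prod_{j=1}^n\Euler(\cE(b_j)).
\end{equation}

\begin{lemma}\label{lem:local}
Suppose $\mu(f)=D$. Let $1,\phi_1,\dots,\phi_d$ be polynomials forming a basis of the local algebra of $f$, with $\phi_i(0)=0$. For $g$ near $f$ let $Z_g$ be the part of the zero scheme of $g$ near the origin. Then near $f$ the set $W_d\subset J$ is defined by the $d$ equations $\Tr_{\cO_{Z_g}}(\phi_i)=0$. If it has codimension $d$ there, then $\mathsf M_d$ is locally the cycle of this complete intersection.
\end{lemma}

\begin{proof}
The only zero of $(p,\tau)$ above $f$ is $(f,Z_f,0)$. For $g\in P^n$ near $f$ the schemes $Z_g$ form a flat family of length $D$ with reduced general member. So $g\mapsto(g,Z_g)$ identifies a neighbourhood of $f$ in $P^n$ with a neighbourhood of $(f,Z_f)$ in our vector bundle. Thus $\mathcal X$ is locally the smooth variety $\{(g,p):g(p)=0\}$. The equation $p=0$ cuts out $J$ transversally, and on $J$ the components of $\tau$ are the traces of the $\phi_i$.
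\end{proof}

On the family $(x_1^D+s_1x_1^{d}+\dots+s_dx_1,x_2,\dots,x_n)$ the traces of $x_1,\dots,x_1^d$ are power sums, and they generate the ideal $(s_1,\dots,s_d)$. So $\overline{A_d}$ has multiplicity one in $\mathsf M_d$.

For $n=2$ the punctual Hilbert scheme is irreducible \cite{Br}, and $W_d$ is the image of a vector bundle over it. Therefore
\begin{equation}\label{plane}
W_d=\overline{A_d}\quad\text{and}\quad M_d=\Tp_d(c)\qquad\text{for }n=2.
\end{equation}

\section{Equivariant localisation and a closed formula}\label{sec:loc}

\subsection{Dropping a variable}
Define
\[
\cZ_n(a_1,\dots,a_n;b_0,\dots,b_n)=\sum_{D\ge0}(-q)^D\int_{\GHilb^D(\CC^n)}\prod_{j=0}^n\Euler(\cE(b_j)).
\]
For $n\le2$ the Hilbert scheme is smooth and irreducible. Its tangent weights \cite[Ch.~5]{Na} show that $\cZ_2(a_1,a_2;b_1,b_2,b_3)$ is the series \eqref{Z2}. The next proof uses the factorisation of such series over torus fixed points, as in \cite{EGL}.

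\begin{proposition}\label{prop:drop}
For $n=2,3$,
\[
\log\cZ_{n-1}(a_1,\dots,a_{n-1};b_1,\dots,b_n)=(-1)^n\frac{b_1\cdots b_n}{a_1\cdots a_{n-1}}\sum_{d\ge0}M_d\big|_{a_n=0}\frac{q^{d+1}}{d+1}.
\]
\end{proposition}

\begin{proof}
Write $L(a_n,b_0)=\log\cZ_n$. Call a series \emph{regular} if its coefficients have no pole along $a_n=0$.

Form the analogue of $\cZ_n$ for $\CC^{n-1}\times\PP^1$. For the factor $j=0$ use the tautological bundle of a line bundle with weights $b_0-ka_n$ and $b_0$ at the two fixed points, where $k\in\{0,1\}$. By localisation the logarithm of this series is
\[
L(a_n,b_0-ka_n)+L(-a_n,b_0).
\]
It is regular. Indeed, the Hilbert scheme is proper over $\mathrm{Sym}^D\CC^{n-1}$, which is a closed subvariety of a representation whose weights are nonzero combinations of $a_1,\dots,a_{n-1}$.

Subtracting the two cases, we see that
\[
\Delta L:=L(a_n,b_0-a_n)-L(a_n,b_0)
\]
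is regular. The coefficients of $L$ are polynomials in $b_0$, and $\Delta$ maps regular series to regular multiples of $a_n$. Hence
\[
-a_n\,\partial_{b_0}L=\log(1+\Delta)L\equiv\Delta L\pmod{a_n}.
\]

Now put $b_0=0$. Since $\cO\subset\cE$, we have $\Euler(\cE(b_0))=b_0c_{D-1}(\cE)+O(b_0^2)$ for $D\ge1$. Thus $L(a_n,0)=0$, and by \eqref{Mint} the left side of the congruence becomes, at $a_n=0$, the right side of the proposition.

Finally, $x_n$ is an invariant section of $\cE(-a_n)$. Its zero set is the irreducible variety $\mathrm{Hilb}^D(\CC^{n-1})$, which has codimension $D$, and the section is transverse at reduced subschemes. So $L(a_n,-a_n)=\log\cZ_{n-1}$.
\end{proof}

\subsection{Differential equations}
Let $n=3$. For a polynomial $Q$ in the weights, symmetric in $b_1$ and $b_2$, let $Q^\flat\in\QQ[a,\e,u]$ be the result of substituting
\begin{equation}\label{weights}
(a_1,a_2,a_3)=(a,0,\e),\qquad b_3=-2\e,
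\end{equation}
and then $b_1+b_2=-\e$ and $b_1b_2=u$. Here $\deg u=2$. Put $\theta=q\,\partial_q$ and
\[
\Gamma=\sum_{d\ge0}\Tp_d\Big(\frac{1+u}{1-a}\Big)q^{d+1},\qquad G=\sum_{d\ge0}M_d^\flat\,q^{d+1}.
\]

\begin{proposition}\label{prop:ode}
We have
\begin{equation}\label{riccati}
\Gamma=q(1+a\,\theta\Gamma+u\Gamma^2).
\end{equation}
Moreover, there is a power series $K$ such that
\begin{equation}\label{system}
\begin{aligned}
G&=q\big(1+a\,\theta G+uG^2-2\e G-uK\big),\\
K&=q\big(\tfrac a2\,\theta K+2uGK+2\e G^2\big).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Put $t=aq$, $\beta_j=b_j/a$ and $\nu=-\e/a$. Write $(\beta)_m$ for the rising factorial.

We have $\cZ_1=\sum_m(\beta_1)_m(\beta_2)_mt^m/m!$, so
\[
\theta\cZ_1=t(\theta+\beta_1)(\theta+\beta_2)\cZ_1.
\]
For $b_1+b_2=0$ and $b_1b_2=u$, Proposition~\ref{prop:drop} and \eqref{plane} give $\theta\log\cZ_1=u\Gamma/a$. This proves \eqref{riccati}.

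In $\cZ_2(a,\e;b_1,b_2,-2\e)$ the box $(0,2)$ contributes zero. So only diagrams with two rows, of lengths $m+s$ and $s$, remain. With $[\beta]_{m,s}=(\beta)_{m+s}(\beta-\nu)_s$, formula \eqref{Z2} becomes
\begin{equation}\label{tworow}
\cZ_2=\sum_{m,s\ge0}t^{m+2s}\,[\beta_1]_{m,s}[\beta_2]_{m,s}\frac{(\nu+m)(2\nu)_m}{m!\,s!\,(\nu)_{m+s+1}}.
\end{equation}

We write this as an integral of Selberg type. What follows is a two-variable case of the methods of \cite{Kan,FoR}, which we derive directly. All identities are rational in the parameters, so we may assume $\beta_1>\nu>0$.

Let $\langle\,\cdot\,\rangle$ be the expectation for the probability density $\rho$ on $\mathbb R_{>0}^2$ proportional to
\[
(x_1x_2)^{\beta_1-\nu-1}e^{-x_1-x_2}|x_1-x_2|^{2\nu}.
\]
As formal series in $t$, put $\Pi=\prod_i(1-tx_i)^{-\beta_2}$, $\psi_i=x_i/(1-tx_i)$, and
\[
I_0=\langle\Pi\rangle,\qquad I_1=\langle\psi_1\Pi\rangle,\qquad I_2=\langle\psi_1\psi_2\Pi\rangle.
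\]
Differentiation in $t$ gives
\[
I_0'=2\beta_2I_1,\quad I_1'=(\beta_2+1)\langle\psi_1^2\Pi\rangle+\beta_2I_2,\quad I_2'=2(\beta_2+1)\langle\psi_1^2\psi_2\Pi\rangle .
\]
For $\chi=1$ and $\chi=\psi_2$ the integral of $\partial_{x_1}(\chi\psi_1\Pi\rho)$ vanishes. That is,
\[
\Big\langle\chi\Pi\Big(\big(\beta_1-\nu+(\beta_2+1)t\psi_1\big)(1+t\psi_1)-\psi_1+\frac{2\nu\psi_1}{x_1-x_2}\Big)\Big\rangle=0 .
\]
After symmetrisation the last term contributes $\nu\langle(1+t\psi_1)(1+t\psi_2)\Pi\rangle$ for $\chi=1$, and zero for $\chi=\psi_2$. We obtain
\begin{equation}\label{linear}
\begin{aligned}
I_1&=\beta_1I_0+(\beta_1+\beta_2+1+\nu)tI_1+t^2I_1'+(\nu-\beta_2)t^2I_2,\\
I_2&=(\beta_1-\nu)I_1+(\beta_1+\beta_2+1-\nu)tI_2+\tfrac12t^2I_2'.
\end{aligned}
\end{equation}

Define homogeneous Gegenbauer polynomials by $\prod_i(1-tx_i)^{-\nu}=\sum_mC_mt^m$. For $\beta_2=\nu$ the first equation of \eqref{linear} gives $\langle C_m\rangle=(\beta_1)_m(2\nu)_m/m!$. At $t=0$ the two equations give $\langle x_1x_2\rangle=\beta_1(\beta_1-\nu)$. Multiplying $\rho$ by $x_1x_2$ raises $\beta_1$ by one, so
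\[
\langle(x_1x_2)^sC_m\rangle=[\beta_1]_{m,s}\,(2\nu)_m/m!.
\]
Gegenbauer's connection formula \cite[(18.18.16)]{DLMF} reads
\[
\Pi=\sum_{m,s\ge0}t^{m+2s}\frac{(\nu+m)[\beta_2]_{m,s}}{s!\,(\nu)_{m+s+1}}(x_1x_2)^sC_m .
\]
Comparing with \eqref{tworow} we get $I_0=\cZ_2$.

Now impose $\beta_1+\beta_2=\nu$. By Proposition~\ref{prop:drop} and the symmetry of $M_d$, we have $\theta\log I_0=2uG/a$. Hence $G=qI_1/(\beta_1I_0)$. With $V=-q^2I_2/(\beta_1\beta_2I_0)$, the equations \eqref{linear} become
\[
G=q(1+a\theta G-2\e G+2uG^2-uV),\qquad V=q(G+\tfrac a2\theta V+uGV).
\]
Setting $K=V-G^2$ gives \eqref{system}.
\end{proof}

\subsection{Coefficient estimates}
Define
\[
\Phi(Q)=[a^8\e^3u^{60}]\,Q^\flat,\qquad \gamma=[a^{11}u^{60}q^{132}]\,\Gamma .
\]
We write $A\ll B$ if the absolute value of each coefficient of $A$ is at most the corresponding coefficient of $B$.

\begin{lemma}\label{lem:bounds}
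We have $\gamma<1.3\cdot10^{63}$ and $|\Phi(M_{131})|<1.4\cdot10^{67}$.
\end{lemma}

\begin{proof}
By homogeneity we may put $u=1$. Write $\Gamma=\sum_g\Gamma_ga^g$ and $\zeta=(1-4q^2)^{-1/2}$. By \eqref{riccati}, $\Gamma_0/q$ is the Catalan series in $q^2$, and $\theta\Gamma_0=\zeta\Gamma_0$. For $g\ge1$,
\[
\Gamma_g=q\zeta\Big(\theta\Gamma_{g-1}+\sum_{0<i<g}\Gamma_i\Gamma_{g-i}\Big).
\]
The Catalan series has value $2$ at $q^2=1/4$, so $\Gamma_1=q\zeta^2\Gamma_0\ll2q^2\zeta^2$. For $g\ge2$ we have
\[
\theta(q^g\zeta^{3g-4})\ll(3g-4)q^g\zeta^{3g-2},\qquad 4q^2\zeta^{3g-2}\ll\zeta^{3g-2}.
\]
By induction $\Gamma_g\ll k_gq^{g+1}\zeta^{3g-1}$, where
\[
k_1=2,\qquad k_g=(3g-4)k_{g-1}+\frac14\sum_{0<i<g}k_ik_{g-i}.
\]
This is the recursion for the moments of the Brownian excursion area \cite{Ta}. It gives
\begin{gather*}
k_2=5,\quad k_3=30,\quad k_4=276.25,\quad k_5=3390,\quad k_6=51765.625,\\
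k_7=944400,\quad k_8<2.004\cdot10^7,\quad k_9=484367550,\\
k_{10}<1.316\cdot10^{10},\quad k_{11}<4\cdot10^{11}.
\end{gather*}
Hence
\[
\gamma\le k_{11}4^{60}\binom{75}{15}<(4\cdot10^{11})(1.33\cdot10^{36})(2.3\cdot10^{15})<1.3\cdot10^{63}.
\]

Let $\tilde\Gamma$ be $\Gamma$ with $a$ replaced by $a+4\e$, and let $\Lambda=\theta\tilde\Gamma$. By \eqref{riccati} and its derivative,
\[
\tilde\Gamma=q(1+a\Lambda+\tilde\Gamma^2+4\e\Lambda),\qquad q(\tilde\Gamma^2+a\theta\Lambda+2\tilde\Gamma\Lambda)\ll\Lambda .
\]
Also $\tilde\Gamma\ll\Lambda$. Induction on the power of $q$ in \eqref{system} now gives $G\ll\tilde\Gamma$ and $K\ll2\e\Lambda$. Therefore
\[
|\Phi(M_{131})|\le4^3\binom{11}3\gamma<1.4\cdot10^{67}.\qedhere
\]
\end{proof}

\section{Pairs of functions on surface singularities}\label{sec:surf}

From now on $n=3$. Let $S=\{f_3=0\}$ be a surface germ with maximal ideal $\fm$. Let $W_d(S)$ be the set of pairs $(f_1,f_2)\in\fm\oplus\fm$ with $\dim\cO_S/(f_1,f_2)\ge d+1$. Codimensions are taken in $\fm\oplus\fm$, or equivalently in $P_0^2$.

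We use the standard fact that polynomials with a non-isolated singularity at the origin have codimension tending to infinity with $r$.

\subsection{Rational double points}

\begin{lemma}\label{lem:ade}
If $S$ is smooth, then $W_d(S)$ is the closure of its $A_d$ locus. If $S$ is a rational double point, then $W_d(S)$ has codimension at least $d-1$.
\end{lemma}

\begin{proof}
The first claim is \eqref{plane}. The reduced Hilbert scheme of $D$ points on a Kleinian surface has a projective symplectic resolution \cite{CGGS}. This resolution is semismall over the symmetric product \cite[Lemma 2.11]{Kal}. So the ideals of colength $D$ in $\cO_S$ form a family of dimension at most $D$. Lying in a given one is a condition of codimension $2d$ on the pair, and $2d-D=d-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Consider a component of $W_d\subset J$ other than $\overline{A_d}$. It is invariant under linear changes of the target. Let $f$ be its general point, and suppose that its codimension is at most $d$.

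Singular equations $f_3$ have codimension $3$. So by Lemma~\ref{lem:ade} the surface $f_3=0$ is neither smooth nor a rational double point. As $r$ is large, its singularity is isolated. Hence $f_3$ has no linear part, and its quadratic part has rank at most one. The same holds for all linear combinations of $f_1,f_2,f_3$. So their quadratic parts are multiples of one square. This condition has codimension $9+(18-5)=22$.

Thus $M_d=\Tp_d(c)$ for $d\le21$, and Proposition~\ref{prop:drop} gives the formula. The kernel of the substitution in the theorem is spanned by the Schur polynomials whose diagram contains $(4,4,4)$ \cite{BR}. It is therefore zero in degrees at most $11$.
\end{proof}

\subsection{Simple elliptic singularities}
Let $S$ be simple elliptic of degree one \cite{Sa}. Its minimal resolution $\tilde S$ has a smooth elliptic exceptional curve $E$, and $\cO_E(-E)=\cO_E(o)$ for a point $o\in E$.

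Let $\fm_k$ be the ideal of functions of order at least $k$ along $E$. For $k\ge1$ we have $H^1(\tilde S,\cO(-kE))=0$ and $\fm_k/\fm_{k+1}=H^0(E,\cO(ko))$. So $\fm_k$ has codimension $\binom k2$ in $\fm=\fm_1$.

Let $Y(S)$ be the set of pairs in $\fm_{11}\oplus\fm_{11}$ whose images in $\fm_{11}/\fm_{12}\cong\CC^{11}$ are linearly dependent. It is irreducible of codimension $120$. By the Porteous formula its class under scaling of $f_1$ and $f_2$ is
\begin{equation}\label{classYS}
[Y(S)]=(b_1b_2)^{55}(b_1^{10}+b_1^9b_2+\dots+b_2^{10}).
\end{equation}

\begin{proposition}\label{prop:elliptic}
We have $Y(S)\subset W_{131}(S)$, and $W_{131}(S)\setminus Y(S)$ has codimension at least $121$.
\end{proposition}

\begin{proof}
By symmetry we may assume that the order $k$ of $f_2$ is at most the order of $f_1$. If $k\ge12$, the pair lies in $Y(S)$. So let $k\le11$, and let $l\le12$ be maximal with $f_1\in\fm_l+(f_2)$. The pairs with given $(k,l)$ form a stratum of codimension $k(k-1)$ if $l=k$, and of codimension
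\[
\binom k2+\binom l2-\binom{l-k}2-1=kl-k-1
\]
if $l>k$.

Write $f_1\equiv g\bmod f_2$ with $g\in\fm_l$. Regard $f_2$ and $g$ as sections of $\cO(-kE)$ and $\cO(-lE)$. The intersection number of $f_1$ and $f_2$ is $kl$ plus the length of the common zero scheme of these sections. The stratum $(11,12)$ is dense in $Y(S)$, which proves the first claim.

On any other stratum $j=132-kl$ is positive. If the pair lies in $W_{131}(S)$, then both sections vanish on some subscheme $\xi\subset\tilde S$ of length $j$ supported on $E$. By \cite{Br} such subschemes form a family of dimension $j$. On each $j$-dimensional component the points of the support move freely along $E$. Since $f_2|_E\ne0$, the divisor $\xi\cap E$ has degree at most $k$.

Consider the exact sequence
\[
0\to I_{\xi'}(-(i+1)E)\to I_\xi(-iE)\to\cO_E(io-\xi\cap E)\to0,
\]
where $\xi'\subsetneq\xi$ is the residual scheme. By induction on the length, $H^1(I_\xi(-iE))=0$ for $i>k$. It follows that $h^1(I_\xi(-kE))\le1$, with equality only if $\xi\cap E\in|ko|$. Call $\xi$ \emph{special} in that case.

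Special subschemes form a family of dimension at most $j-1$, because $E$ has genus one. They do not occur when $l=k$, since $g|_E$ would then be proportional to $f_2|_E$, against the maximality of $l$.

So a given $\xi$ imposes $j$ conditions on $f_2$, or at least $j-1$ if it is special. It imposes $j$ conditions on $f_1$: the ambiguity in $g$ is a multiple of the section $f_2$, which vanishes on $\xi$. Hence $W_{131}(S)$ has codimension at least $j$ in the stratum. The total codimension is at least $132-k$ if $l=k\le11$, and at least $131-k$ if $l>k$ and $k\le10$. Both numbers are at least $121$.
\end{proof}

\subsection{A family of double planes}
Write $x,y,z$ for $x_1,x_2,x_3$. Let $\mathbb A\subset P_0$ be the affine space of polynomials
\[
f_3=z^2+\alpha z+\varphi(x,y),\qquad\varphi=\sum_{i+j>0}\varphi_{ij}x^iy^j .
\]
It is invariant under the subtorus \eqref{weights}. The coordinate $\alpha$ has weight $-\e$, and $\varphi_{ij}$ has weight $ia-2\e$. The family $P_0^2\times\mathbb A$ is transverse to all contact orbits, because $z$, the polynomials in $x,y$, and the multiples of $\partial_zf_3$ by elements of $P_0$ span all jets vanishing at the origin.

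Remove from $\mathbb A$ the subspace $\alpha=\varphi_{01}=\varphi_{02}=\varphi_{03}=0$, whose class is $8\e^4$. If one of $\alpha,\varphi_{01},\varphi_{02}$ is nonzero, the germ $f_3=0$ is smooth, a rational double point of type A, or non-isolated. Otherwise $\varphi_{03}\ne0$, and the preparation theorem gives
\[
\varphi=\text{unit}\cdot(\tilde y^3+g(x)\tilde y+h(x)),\qquad g=\sum_{i\ge1}g_ix^i,\quad h=\sum_{i\ge1}h_ix^i,
\]
where $\tilde y-y$ is a function of $x$. An isolated singularity of this form is a rational double point unless
\begin{equation}\label{nonmin}
g_1=g_2=g_3=h_1=\dots=h_5=0;
\end{equation}
see \cite[Lecture III]{Mi}. If \eqref{nonmin} holds and $4g_4^3+27h_6^2\ne0$, it is simple elliptic of degree one.

The functions $g_i$ and $h_i$ have weight $ia$. The equations \eqref{nonmin} can be solved successively for $\varphi_{i0}$, $i\le5$, and $\varphi_{i1}$, $i\le3$. Together with $\alpha=\varphi_{01}=\varphi_{02}=0$ they therefore cut out transversally an irreducible subvariety of codimension $11$. Its class is
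\begin{equation}\label{classell}
(-\e)(-2\e)^2\cdot3!\,a^3\cdot5!\,a^5=-2880\,a^8\e^3 .
\end{equation}

Remove further the non-isolated singularities, and the part of this subvariety where $4g_4^3+27h_6^2=0$. These are closed sets of codimension at least $12$. Let $U$ be what remains, and let $U_{\rm ell}\subset U$ be the simple elliptic locus. The equivariant Chow ring of $P_0^2\times U$ is the quotient of $\QQ[a,\e,b_1,b_2]$ by an ideal contained in
\[
\mathfrak I=(\e^4)+(a,\e)^{12}.
\]

Let $Y\subset P_0^2\times U_{\rm ell}$ be the irreducible variety with fibres $Y(S)$. It has codimension $11+120=131$ in $P_0^2\times U$. By Lemma~\ref{lem:ade} and Proposition~\ref{prop:elliptic}, the part of $W_{131}$ in $P_0^2\times U$ consists of the closure of the $A_{131}$ locus, the variety $Y$, and pieces of codimension at least $132$.

By transversality the same description holds on the open subset of $J$ swept out by $P_0^2\times U$ under the contact group. Let $\mathcal Y$ be the component swept out by $Y$. It differs from $\overline{A_{131}}$, since its points have corank three. On this open set
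\[
\mathsf M_{131}=[\overline{A_{131}}]+\kappa[\mathcal Y]
\]
for some $\kappa$. We restrict this to $P_0^2\times U$. Modulo $\mathfrak I$ the class of $Y$ is the product of \eqref{classYS} and \eqref{classell}. So under \eqref{weights},
\begin{equation}\label{compare}
M_{131}\equiv\Tp_{131}(c)-2880\,\kappa\,a^8\e^3(b_1b_2)^{55}(b_1^{10}+\dots+b_2^{10})\pmod{\mathfrak I}.
\end{equation}

\section{The multiplicity of the second component}\label{sec:mult}

We compute $\kappa$ at a quasi-homogeneous point of $\mathcal Y$. The main task is to show that $\overline{A_{131}}$ does not pass through this point.

\subsection{A transverse slice}
Give $x,y,z$ the degrees $1,2,3$. Put $F_3=z^2+y^3+x^6$, $R=\CC[x,y,z]/(F_3)$ and $E=\operatorname{Proj}R$. Then $R_k=H^0(E,\cO(ko))$, where $o$ is the zero of $x$. We lift each $R_k$ to a space of homogeneous polynomials.

Let $B\subset R_{12}\times R_{11}$ be the open set of pairs $(F_1,F_2)$ such that $F_2$ has eleven distinct zeros $q_i\ne o$ on $E$, and $F_1$ vanishes at none of them. Put $F=(F_1,F_2,F_3)$. Let $N$ be the $131$-dimensional space of triples $\eta=(\eta_1,\eta_2,\eta_3)$ with
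\begin{gather*}
\eta_1\in R_1\oplus\dots\oplus R_{10}\oplus xR_{10},\qquad \eta_2\in R_1\oplus\dots\oplus R_{10},\\
\eta_3\in\langle z,\ y^2,\ y,xy,x^2y,x^3y,\ x,x^2,x^3,x^4,x^5\rangle .
\end{gather*}
The zero scheme of $F+\eta$ in $\CC^3$ has length $12\cdot11\cdot6/6=132$. So $F+\eta\in W_{131}$ if and only if the origin is its only zero.

The proof of the next lemma follows Mumford's use of $2$-forms on families of zero-cycles \cite{Mu}.

\begin{lemma}\label{lem:isolated}
For general $(F_1,F_2)\in B$ we have $(F+N)\cap W_{131}=\{F\}$.
\end{lemma}

\begin{proof}
Let $\omega$ be a nonzero holomorphic $1$-form on $E$. Put $v_i=(F_1/x^{12})(q_i)$, and consider the $2$-form
\[
\sigma=\sum_{i=1}^{11}d\log v_i\wedge q_i^*\omega
\]
on $B$. By Abel's theorem $\sum q_i^*\omega=0$. By Riemann--Roch the $v_i$ and $q_1,\dots,q_{10}$ have independent differentials. So $\sigma$ has rank $20$ everywhere.

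Suppose that for general $(F_1,F_2)$ there is $\eta\ne0$ with $f=F+\eta\in W_{131}$. A translation brings $f_3$ to the form $F_3+g(x)y+h(x)$, with $\deg g\le3$ and $\deg h\le4$. Up to weighted scaling, these surfaces are the cone $F_3=0$ and an $8$-parameter family. By the criterion \eqref{nonmin}, the members of that family have only rational double points. Translations and scalings, with the equations renormalised, preserve the leading forms $F_j$.

We can therefore fix one surface $S$ and an irreducible family $B'$ of the resulting pairs $(f_1,f_2)$, such that the image of $B'$ in $B$ has codimension at most $8$, and is dense if $S$ is the cone. Each pair has a single common zero $p$ on $S$. At a general point of $B'$,
\begin{equation}\label{rank}
\operatorname{rank}\sigma\ge4,\qquad\text{and }\operatorname{rank}\sigma=20\text{ if $S$ is the cone}.
\end{equation}

Let $\bar S$ be the minimal resolution of the closure of $S$ in $\PP(1,1,2,3)$. Its curve at infinity is $E$. The form $\Omega=dx\wedge dy/z$ has a simple pole along $E$, and we may take $\omega$ to be its residue. It has no other pole, except for a simple pole along the exceptional curve $E_0\cong E$ when $S$ is the cone.

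The curve $f_2=0$ meets $E$ transversally at the $q_i$. It is reduced, because each of its components meets $E$. After replacing $B'$ by a smooth variety dominating it, the normalisations of these curves form a smooth proper family $\mathcal C\to B'$ with a map to $\bar S$. We may assume that the points over $E$, over $p$ and over $E_0$ form disjoint sections.

The $3$-form $d\log f_1\wedge\Omega$ on $\mathcal C$ has logarithmic poles along these sections and no other poles. Its residues are $2$-forms on $B'$. Their sum is zero, by the residue theorem on the fibres. They are as follows.
\begin{enumerate}
\item The residues at the $q_i$ add up to $\pm\sigma$.
\item If $p$ is a smooth point of $S$, the residues over $p$ add up to $132\,p^*\Omega$, which has rank at most $2$. If $p$ is a rational double point they vanish, because the sections map to curves in $\bar S$.
\item Let $S$ be the cone, and let $k\le11$ be the lowest degree occurring in $f_2$. The sections $s_j$ over $E_0$, with their intersection multiplicities $m_j$, satisfy $\sum m_js_j\in|ko|$. So there are at most $k$ of them, and $\sum m_js_j^*\omega=0$. The residue at $s_j$ has the form $\delta_j\wedge s_j^*\omega$ for a $1$-form $\delta_j$. If $p$ is not the vertex, then $\delta_j=m_j\,d\log f_1(0)$ up to a common sign, and these residues cancel. If $p$ is the vertex, their sum has rank at most $2(k-1)$.
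\end{enumerate}

By \eqref{rank}, the only possibility is that $S$ is the cone, $p$ is its vertex and $k=11$. This means $\eta_3=\eta_2=0$. The curve $F_2=0$ on the cone consists of eleven affine lines through the vertex. On each of them $f_1$ is a polynomial of degree $12$ vanishing only at the vertex. So $\eta_1$ vanishes on this curve. As $F_2\notin xR_{10}$, we get $\eta_1=0$, a contradiction.
\end{proof}

\subsection{The multiplicity}

\begin{proposition}\label{prop:kappa}
$\kappa=2^{28}\,3^{16}\,5^9\,7^9\,11^{10}\,13^{10}\,17^6\,19^4\cdot23>2.35\cdot10^{65}$.
\end{proposition}

\begin{proof}
Take $F$ as in Lemma~\ref{lem:isolated}. Let $N_+\subset J$ be spanned by the monomials of degree at least $\deg F_j$ in the $j$th component.

We claim that near $F$ the set $W_{131}$ meets $F+N+N_+$ exactly in $F+N_+$. The germs in $F+N_+$ near $F$ are semi-quasi-homogeneous with $\mu=132$, so they lie in $W_{131}$. Conversely, suppose that points $F+\eta+\eta_+\in W_{131}$ with $\eta\ne0$ tend to $F$. Apply the scaling
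\[
f_j\mapsto s^{-\deg F_j}f_j(sx,s^2y,s^3z),
\]
with $0<s\le1$ chosen so that $\eta$ acquires norm one. This does not enlarge $\eta_+$. A limit point then contradicts Lemma~\ref{lem:isolated}.

The space $N+N_+$ is transverse to the contact orbit of $F$. In the first two components this holds because multiples of $F_2$ and $F_3$ are tangent to the orbit. In the third component the missing monomials $xz,x^2z,yz,xy^2$ come from the vector fields $x\partial_z,x^2\partial_z,y\partial_z,x\partial_y$.

Hence near $F$ the reduced variety $W_{131}$ is smooth of codimension $131$ and transverse to $F+N$. Since $F\in Y$, it coincides there with $\mathcal Y$. By Lemma~\ref{lem:local}, $\kappa$ is the colength of the ideal $(\Tr\phi_1,\dots,\Tr\phi_{131})$ in $\CC[N]$.

Give the coefficient of a monomial of degree $i$ in $\eta_j$ the degree $\deg F_j-i$. Then $\CC[N][x,y,z]/(F+\eta)$ is a graded free $\CC[N]$-module. If we choose the $\phi_i$ homogeneous, then $\Tr\phi_i$ is homogeneous of degree $\deg\phi_i$. By the weighted B\'ezout theorem, $\kappa$ is the product of the degrees of the $\phi_i$ divided by the product of the degrees of the coordinates on $N$.

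The local algebra of $F$ has Hilbert series
\[
\Big(1+\frac t{(1-t)^2}\Big)(1-t^{11})(1-t^{12})=1+\sum_{i=1}^{10}i\,(t^i+t^{23-i})+10t^{11}+10t^{12}+t^{23}.
\]
The degrees of the coordinates of $\eta_3$ have product $3\cdot2\cdot4!\cdot5!=17280$. Therefore
\[
\kappa=\frac{23\cdot11^{10}\cdot12^{10}}{17280}\prod_{i=1}^{10}\left(\frac{i\,(23-i)}{(11-i)(12-i)}\right)^{i},
\]
which factors as stated.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We apply $\Phi$ to \eqref{compare}. It vanishes on the symmetric elements of $\mathfrak I$. For $b_1+b_2=-\e$ we have $b_1^{10}+\dots+b_2^{10}\equiv-u^5\pmod\e$. Hence
\[
\Phi(\Tp_{131}(c))=\Phi(M_{131})-2880\,\kappa .
\]
Lemma~\ref{lem:bounds} and Proposition~\ref{prop:kappa} give
\begin{equation}\label{large}
|\Phi(\Tp_{131}(c))|>6.7\cdot10^{68}-1.4\cdot10^{67}>6.5\cdot10^{68}.
\end{equation}

Consider next the total class $(1+u)/(1-a)$. It has $c_1=a$ and $c_i=a^i+ua^{i-2}$ for $i\ge2$. So for $\lambda\vdash131$ the coefficient of $a^{11}u^{60}$ in $c_\lambda$ is $\binom{p(\lambda)}{60}$. By Lemma~\ref{lem:bounds},
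\[
\sum_\lambda\binom{p(\lambda)}{60}t_\lambda=\gamma<1.3\cdot10^{63}.
\]
This is the first inequality.

For the second, observe that
\[
c^\flat=\frac{1-2\e}{1-a}+u\,\frac{1-2\e}{(1-a)(1-\e)}\ll\frac{1+u}{1-(a+2\e)}.
\]
It follows that
\[
|\Phi(c_\lambda)|\le2^3\binom{11}3\binom{p(\lambda)}{60}=1320\binom{p(\lambda)}{60}.
\]
With \eqref{large} we obtain
\[
\sum_\lambda\binom{p(\lambda)}{60}|t_\lambda|>\frac{6.5\cdot10^{68}}{1320}>4\cdot10^{65}.
\]

The two sums differ, so $t_\lambda<0$ for some $\lambda$ with $p(\lambda)\ge60$. By \eqref{shift} the same negative number is a coefficient of $\Tp_{131}^\ell$ for every $\ell\ge0$. \qed

\begin{thebibliography}{99}

\bibitem{B1} G. B\'erczi, \emph{Thom polynomials of Morin singularities and the Green--Griffiths--Lang conjecture}, arXiv:1011.4710.

\bibitem{B2} G. B\'erczi, \emph{Non-reductive geometric invariant theory and Thom polynomials}, arXiv:2012.06425.

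\bibitem{BF} G. B\'erczi and L. M. Feh\'er, \emph{Positivity in classical enumerative geometry: a case study in synchronized AI-assisted mathematics}, arXiv:2605.25271.

\bibitem{BS1} G. B\'erczi and A. Szenes, \emph{Thom polynomials of Morin singularities}, Ann. of Math. 175 (2012), 567--629.

\bibitem{BS2} G. B\'erczi and A. Szenes, \emph{Multiple-point residue formulas for holomorphic maps}, arXiv:2112.15502.

\bibitem{BR} A. Berele and A. Regev, \emph{Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras}, Adv. Math. 64 (1987).

\bibitem{Br} J. Brian\c con, \emph{Description de $\mathrm{Hilb}^n\,\CC\{x,y\}$}, Invent. Math. 41 (1977).

\bibitem{CGGS} A. Craw, S. Gammelgaard, \'A. Gyenge and B. Szendr\H oi, \emph{Punctual Hilbert schemes for Kleinian singularities as quiver varieties}, Algebr. Geom. 8 (2021).

\bibitem{EG} D. Edidin and W. Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. 120 (1998).

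\bibitem{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001).

\bibitem{FR} L. M. Feh\'er and R. Rim\'anyi, \emph{Thom series of contact singularities}, Ann. of Math. 176 (2012), 1381--1426.

\bibitem{FoR} P. J. Forrester and E. M. Rains, \emph{A Fuchsian matrix differential equation for Selberg correlation integrals}, Comm. Math. Phys. 309 (2012).

\bibitem{Gr} M. Granger, \emph{G\'eom\'etrie des sch\'emas de Hilbert ponctuels}, M\'em. Soc. Math. France (1983).

\bibitem{Ia} A. Iarrobino, \emph{Deforming complete intersection Artin algebras}, Proc. Sympos. Pure Math. 40, Part 1 (1983).

\bibitem{Kal} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem{Kan} J. Kaneko, \emph{Selberg integrals and hypergeometric functions associated with Jack polynomials}, SIAM J. Math. Anal. 24 (1993).

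\bibitem{Kaz} M. Kazarian, \emph{Multisingularities, cobordisms, and enumerative geometry}, Russian Math. Surveys 58 (2003).

\bibitem{MR} R. Marangell and R. Rim\'anyi, \emph{The general quadruple point formula}, Amer. J. Math. 132 (2010).

\bibitem{Mi} R. Miranda, \emph{The basic theory of elliptic surfaces}, ETS Editrice, Pisa, 1989.

\bibitem{Mu} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969).

\bibitem{Na} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.

\bibitem{Ne} N. Nekrasov, \emph{Seiberg--Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. 7 (2003).

\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge Univ. Press, 2010.

\bibitem{PW} P. Pragacz and A. Weber, \emph{Positivity of Schur function expansions of Thom polynomials}, Fund. Math. 195 (2007).

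\bibitem{R1} R. Rim\'anyi, \emph{Thom polynomials, symmetries and incidences of singularities}, Invent. Math. 143 (2001).

\bibitem{R2} R. Rim\'anyi, \emph{Thom polynomials. A primer}, arXiv:2407.13883.

\bibitem{Sa} K. Saito, \emph{Einfach-elliptische Singularit\"aten}, Invent. Math. 23 (1974).

\bibitem{Ta} L. Tak\'acs, \emph{A Bernoulli excursion and its various applications}, Adv. in Appl. Probab. 23 (1991).

\end{thebibliography}

\end{document}
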